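\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,titlesec,tikz}
\usepackage[left=1in,top=1in,right=1in]{geometry}
\usepackage{hyperref}

\newtheorem{construction}{Construction}[section]
\newtheorem{lemma}[construction]{Lemma}
\newtheorem{prop}[construction]{Proposition}
\newtheorem{question}[construction]{Question}
\theoremstyle{definition}
\newtheorem{definition}[construction]{Definition}
\titleformat*{\section}{\normalsize\bfseries\filcenter}
\titleformat*{\subsection}{\normalsize\bfseries}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\must}{\mu_{\mathrm{st}}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\Int}{Int}

\title{Thin Lagrangian suspensions and the instability of Hofer's norm}
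\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the stabilization $\phi\mapsto\phi\times\id_N$ by a closed symplectic manifold $N$ does not preserve Hofer's norm. The norm can already drop when $N$ is a small sphere. Every closed surface has Hamiltonian diffeomorphisms of arbitrarily large norm whose stabilizations by suitable products of spheres have arbitrarily small norm. Moreover, stabilization can make the growth rate of any autonomous flow on $S^2$ arbitrarily small. The constructions iterate a suspension trick of Hicks and Mak.
\end{abstract}

\section{Introduction}

A measurement made in a symplectic manifold $M$ can be repeated in a product $M\times N$, and a ``stabilization problem'' asks whether the answer changes. Take $M$ and $N$ closed, and let the measurement be the Hofer norm of $\phi\in\Ham(M)$. Pulling back Hamiltonians gives
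\begin{equation}\label{eq:stab}
\|\phi\times\id_N\|\le\|\phi\|.
\end{equation}
Is this always an equality? If not, are the two sides at least comparable, with constants depending only on $M$?

The available evidence points towards stability. Floer-theoretic lower bounds often pass to products through a K\"unneth formula (see for instance \cite{PSS17}). Polterovich and Shelukhin \cite{PS23} found that bounds coming from Lagrangian links, which look purely two-dimensional, can also survive multiplication by a small sphere. In the other direction, the usual way to shorten a Hamiltonian path is to spread it over many disjoint copies of its support. A closed factor seems to give no help with this, since the supports of $\phi$ and $\phi\times\id_N$ fill the same fraction of the volume. We know of no earlier example in which \eqref{eq:stab} is strict.

In this paper we answer both questions negatively (Problem II below). The starting point is an idea of Hicks and Mak \cite{HM}: an intersection that can be removed with little energy disappears after taking the product with a circle, because the required isotopy can be inserted as a Lagrangian suspension with a small shadow.

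Throughout, $S^2_a$ is the round sphere of area $a$, $K\subset S^2_a$ is its equator, and $S^2=S^2_1$.

\subsubsection*{Problem I: Packing after Stabilization}

Let $L\subset S^2$ be a circle bounding a disk of area $r<1/2$. The number of disjoint Hamiltonian images of $L$ is limited by area. This argument does not apply to the torus $L\times K\subset S^2\times S^2_a$, for which the following is known. The obstruction builds on work of Mak and Smith \cite{MS21}.
\begin{description}
\item[Obstruction {\cite[Theorem C]{PS23}}:] If $\frac1{k+1}<r<\frac1k$ and $a$ is small enough, then $L\times K$ does not have $k+1$ pairwise disjoint Hamiltonian images.
\item[Construction {\cite[Problem II]{HM}}:] If $r=\frac1{k+1}$, then it has $k+1$ such images for every $a>0$.
\end{description}
We show that the gains from successive spheres accumulate. However small $a$ is, no bound on the packing number survives repeated stabilization.

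\begin{construction}\label{c:pack}
Let $M$ be closed. Let $X\subset M$ be a compact set that is displaced by the time-one map of a Hamiltonian $G$ with $|G|\le E$. Given $a>0$ and $k\ge2$, put $m=\binom k2\lceil 16E/a\rceil$. Then there are $g_1,\dots,g_k\in\Ham(M\times(S^2_a)^m)$ with $\|g_j\|\le ma/4$ such that the sets $g_j(X\times K^m)$ are pairwise disjoint.
\end{construction}

\subsubsection*{Problem II: Shortening Hamiltonian Diffeomorphisms}

The second problem is the comparison of the two sides of \eqref{eq:stab}. The closest earlier result is on the side of rigidity.
\begin{description}
\item[Obstruction {\cite[Theorems A and B]{PS23}}:] The group $\Ham(S^2)$ contains an isometric copy of the space $C^\infty_c(I)$ of functions on an interval, with its uniform norm. For small $a$, this copy can be chosen so that its stabilization is bi-Lipschitz embedded in $\Ham(S^2\times S^2_a)$, and isometrically embedded in the universal cover.
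\end{description}
Our main result is the following.

\begin{construction}\label{c:main}
For every closed symplectic surface $\Sigma$ and every $\eps>0$, there are $\phi\in\Ham(\Sigma)$ and $N=(S^2_a)^m$ such that
\[
\|\phi\|>1/\eps\qquad\text{and}\qquad\|\phi\times\id_N\|<\eps .
\]
\end{construction}

Thus the stable norm $\inf_N\|\phi\times\id_N\|$ defines neither the topology nor the large-scale geometry of Hofer's metric. Here $m$ is large, but a strict drop occurs already in the four-dimensional setting of \cite{PS23}.

\begin{construction}\label{c:four}
For every $0<a\le 1/50$ there is $H\in C^\infty(S^2)$ such that $\|\phi^t_H\|$ grows linearly and $\|\phi^t_H\times\id_{S^2_a}\|\le\frac78\|\phi^t_H\|$ for all large $t$.
\end{construction}

\subsubsection*{Problem III: Slowing Down Autonomous Flows}

The growth rate of a function $H\in C^\infty(M)$ is $\mu(H)=\lim_{t\to\infty}\|\phi_H^t\|/t$. We write $H_N$ for the pullback of $H$ to $M\times N$. On the sphere there are many flows with $\mu(H)>0$.
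\begin{description}
\item[Obstruction {\cite{Pol98}}:] If $H\in C^\infty(S^2)$ has mean zero and is positive on the equator, then $\mu(H)>0$.
\item[Obstruction {\cite{CGHS,PS23}}:] There are spaces of commuting functions on $S^2$, of arbitrarily large dimension, on which $\mu$ is a norm.
\end{description}
None of this growth is stable.

\begin{construction}\label{c:growth}
For every $H\in C^\infty(S^2)$ and every $\eps>0$, there is a product of spheres $N$ with $\mu(H_N)<\eps$. The same holds when $H$ is a smooth function of the standard moment map on $\CC P^n$.
\end{construction}

In Constructions \ref{c:main} and \ref{c:growth} the manifold $N$ depends on $\eps$. We do not decide whether stabilization by one fixed $N$ is always a quasi-isometric embedding; see Question \ref{q:fixed}.

\subsection{Background: Suspensions and Hofer's Norm}

Closed symplectic manifolds are assumed connected. Our sign convention is that $\dot\theta=\partial_uH$ and $\dot u=-\partial_\theta H$ when $\omega=du\wedge d\theta$. Hofer's norm is
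\[
\|\phi\|=\inf\Big\{\int_0^1\osc H_t\,dt\;:\;\phi^1_H=\phi\Big\},\qquad\osc=\max-\min .
\]
It defines a bi-invariant metric \cite{Pol01}. For autonomous $F$ and $G$ we have $\|\phi_G^{-t}\phi_F^t\|\le t\osc(F-G)$. If they Poisson commute, then $\phi^t_{F+G}=\phi^t_F\phi^t_G$.

On $S^2_a$ we use cylindrical coordinates $(y,\vartheta)\in[-a/2,a/2]\times\RR/\ZZ$ with $\omega=dy\wedge d\vartheta$, so that $K=\{y=0\}$. The function $y$ generates the rotations $R_s$, $s\in\RR/\ZZ$. A quarter turn about any axis therefore has norm at most $a/4$, and a half turn has norm at most $a/2$.

The \emph{suspension} of a Lagrangian $L\subset M$ under a Hamiltonian $G_t$ is the Lagrangian cobordism
\[
L\times[0,1]\to M\times\RR^2,\qquad (x,t)\mapsto\big(\phi^t_G(x),\,-G_t(\phi^t_G(x)),\,t\big).
\]
Its projection to the plane, the \emph{shadow}, has area at most $\int_0^1\osc G_t\,dt$. We will apply the same formula to arbitrary compact sets.

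Our upper bounds rest on a form of Sikorav's trick \cite{Sik90}, which is also the link between packing and Hofer's norm in \cite{PS23}.

\begin{lemma}\label{l:sikorav}
Let $F\in C^\infty(M)$ and $t\ge0$.
\begin{enumerate}
\item[(a)] If $g\in\Ham(M)$ and $F\circ g^{-1}$ Poisson commutes with $F$, then $\|\phi^t_{F\circ g^{-1}-F}\|\le2\|g\|$.
\item[(b)] If $k\ge2$ and $g_1,\dots,g_k\in\Ham(M)$ are such that the sets $g_j(\supp F)$ are pairwise disjoint, then
\[
\|\phi^t_F\|\le\frac{t\osc F}{k}+2\sum_{j}\|g_j\| .
\]
In particular $\mu(F)\le\osc F/k$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map in (a) is the commutator $g\phi_F^tg^{-1}\phi_F^{-t}$. For (b), put $f=\phi_F^{t/k}$. By bi-invariance, the distance from $f^k$ to $\prod_jg_jfg_j^{-1}$ is at most $2\sum_j\|g_j\|$. The latter product is generated by $\frac tk\sum_jF\circ g_j^{-1}$. The summands have disjoint supports and $F$ takes the value $0$, so this function has oscillation at most $t\osc F/k$.
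\end{proof}

The only Floer theory we need is contained in the next lemma. Call a union of disjoint circles in a closed surface an \emph{equal-area link} if the closures of the complementary components are planar and all have the same area.

\begin{lemma}\label{l:link}
Let $L_1\cup\dots\cup L_r$ be an equal-area link in a closed surface $\Sigma$ of area one. Let $H\in C^\infty(\Sigma)$ take the constant value $c_i$ on $L_i$. Then for $t\ge0$,
\[
\|\phi_H^t\|\ge t\Big(\frac1r\sum_ic_i-\int_\Sigma H\,\omega\Big)-1 .
\]
\end{lemma}
\begin{proof}
The link is monotone in the sense of \cite[Definition 1.12]{CGHMSS}. By \cite[Theorem 1.13]{CGHMSS} there is a number $c(F)$, defined for every time-dependent Hamiltonian $F$, with three properties. It satisfies $c(F)\le\int_0^1\max F_s\,ds$. For $F$ of mean zero, it depends only on the class of the path $\phi^s_F$ in the universal cover of $\Ham(\Sigma)$. If $F$ is autonomous and constant on each $L_i$, it is the average of these $r$ constants.

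We may assume that $H$ has mean zero. Then any path from the identity that is homotopic to $\{\phi_H^s\}_{s\le t}$ with fixed endpoints has Hofer length at least $c(tH)=\frac tr\sum_ic_i$. In positive genus, $\Ham(\Sigma)$ is simply connected. For the sphere its fundamental group is $\ZZ/2$, generated by a rotation loop of length $1$ \cite[Section 7.2]{Pol01}. The estimate follows.
\end{proof}

\section{Construction One: Packing $X\times K^m$}

This section proves Construction \ref{c:pack}. We cut a displacing isotopy into short pieces and let each new sphere absorb one piece. The construction has to bring two of our sets closer to being disjoint without harming any other pair.

Fix $a>0$. Call $\psi\in\Ham(M)$ \emph{short} if it is the time-one map of a Hamiltonian $G$ with $|G|\le a/16$. Inverses and stabilizations of short maps are short. Let $K'\subset S^2_a$ be the great circle through the poles made of the meridians $\vartheta=0,\frac12$. Let $K''$ be the one made of the meridians $\vartheta=\frac14,\frac34$.

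The next lemma is a symmetric version of the construction in \cite[Sections 2 and 3]{HM}. It replaces $A\times K$ by a concatenation of four suspensions, as in Figure \ref{fig:step}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[xscale=2.2,yscale=1.1]
\fill[gray!15] (0,-1) rectangle (4,1);
\foreach \i in {0,1,2,3}{
\draw[fill=orange!25] (\i,0) .. controls (\i+.35,.9) and (\i+.65,.9) .. (\i+1,0)
 .. controls (\i+.65,-.9) and (\i+.35,-.9) .. (\i,0);}
\foreach \i in {0,2,4}{\draw[blue,thick] (\i,-1)--(\i,1) node[above]{$K'$};\node[below] at (\i,-1){$A$};}
\foreach \i in {1,3}{\draw[red,thick] (\i,-1)--(\i,1) node[above]{$K''$};\node[below] at (\i,-1){$\psi(A)$};}
\end{tikzpicture}
\caption{The shadow of $g(A\times K)$ in $S^2_a$, with $\vartheta$ horizontal and $y$ vertical. The lower labels give the fibers over the points where the shadow meets $K'$ and $K''$.}
\label{fig:step}
\end{figure}

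\begin{lemma}\label{l:susp}
Let $\psi\in\Ham(M)$ be short. There is $g\in\Ham(M\times S^2_a)$ with $\|g\|\le a/8$ such that, for every $A\subset M$,
\[
g(A\times K)\cap(M\times K')\subset A\times K',\qquad
g(A\times K)\cap(M\times K'')\subset\psi(A)\times K''.
\]
\end{lemma}
\begin{proof}
Write $\psi=\phi^1_G$ with $|G|\le a/16$, and put $\lambda(\vartheta)=\sin^2(2\pi\vartheta)$. Away from the poles, consider the Hamiltonian
\[
\Gamma_s(x,y,\vartheta)=\lambda(\vartheta)\,G_{s\lambda(\vartheta)}(x),\qquad s\in[0,1].
\]
Its flow preserves $\vartheta$, and the $M$-component of a trajectory is $x(s)=\phi_G^{s\lambda}(x)$. Since $\{G_t,G_t\}=0$,
\[
\frac{d}{ds}\Big(s\lambda'G_{s\lambda}(x(s))\Big)=\lambda'G_{s\lambda}(x(s))+s\lambda\lambda'(\partial_tG)_{s\lambda}(x(s))=\partial_\vartheta\Gamma_s .
\]
Hence the trajectory starting at $(x,0,\vartheta)\in M\times K$ is
\begin{equation}\label{eq:traj}
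s\mapsto\big(x(s),\,-s\lambda'(\vartheta)G_{s\lambda}(x(s)),\,\vartheta\big).
\end{equation}
As $|\lambda'|\le2\pi$, it stays in the region $|y|\le\pi a/8<0.4a$.

Multiply $\Gamma_s$ by a function of $y$ with values in $[0,1]$ that equals $1$ for $|y|\le0.45a$ and vanishes near the poles. Let $g$ be the resulting time-one map. Then $\|g\|\le a/8$, and $g$ is given on $M\times K$ by \eqref{eq:traj} with $s=1$. If such an image point lies over $K'$, then $\lambda(\vartheta)=0$ and its $M$-component is $x$. If it lies over $K''$, then $\lambda(\vartheta)=1$ and its $M$-component is $\psi(x)$.
\end{proof}

To iterate the lemma we need to measure how far two sets are from being disjoint.

\begin{definition}
For compact $A,B\subset M$, let $\sep(A,B)$ be the least $n\ge0$ for which there are short maps $\psi_1,\dots,\psi_n$ with $\psi_n\cdots\psi_1(A)\cap B=\emptyset$. If there is no such $n$, set $\sep(A,B)=\infty$.
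\end{definition}

This quantity is symmetric in $A$ and $B$, and it vanishes exactly when they are disjoint.

\begin{lemma}\label{l:step}
Let $A_1,\dots,A_k\subset M$ be compact, with $0<\sep(A_1,A_2)<\infty$. There are $f_j\in\Ham(M\times S^2_a)$ with $\|f_j\|\le a/4$ such that the sets $A_j'=f_j(A_j\times K)$ satisfy
\[
\sep(A_1',A_2')<\sep(A_1,A_2),\qquad\sep(A_i',A_j')\le\sep(A_i,A_j)\quad\text{for all }i\ne j.
\]
\end{lemma}
\begin{proof}
Let $A,B\subset M$, $C\subset S^2_a$ and $A'\subset M\times S^2_a$ be compact. We claim that
\begin{equation}\label{eq:slice}
A'\cap(M\times C)\subset A\times C\quad\Longrightarrow\quad\sep(A',B\times C)\le\sep(A,B).
\end{equation}
Indeed, if $\varphi$ displaces $A$ from $B$, then $\varphi\times\id$ preserves $M\times C$ and so displaces $A'$ from $B\times C$.

Let $n=\sep(A_1,A_2)$, and choose short maps with $\psi_n\cdots\psi_1(A_1)\cap A_2=\emptyset$. Let $f_1$ be the map of Lemma \ref{l:susp} for $\psi=\psi_1$. Let the other $f_j$ be quarter turns of the sphere, chosen so that $A_2'=A_2\times K''$ and $A_j'=A_j\times K'$ for $j\ge3$. By Lemma \ref{l:susp} and \eqref{eq:slice},
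\[
\sep(A_1',A_2')\le\sep(\psi_1(A_1),A_2)\le n-1,\qquad\sep(A_1',A_j')\le\sep(A_1,A_j)\quad(j\ge3).
\]
For $i,j\ge2$ both sets are products, and \eqref{eq:slice} applies directly.
\end{proof}

\begin{proof}[Proof of Construction \ref{c:pack}]
Put $n=\lceil16E/a\rceil$. Dividing the time interval into $n$ equal parts writes $\phi_G^1$ as a product of $n$ short maps, so $\sep(X,X)\le n$. Start with $A_1=\dots=A_k=X$. Then $\sum_{i<j}\sep(A_i,A_j)\le m$.

We now add $m$ spheres, one at a time. If two of the current sets intersect, we apply Lemma \ref{l:step} to that pair in the current product manifold, which lowers the sum by at least one. Otherwise we replace each set by its product with $K$. After $m$ steps the sets are pairwise disjoint. The $j$-th set is the image of $X\times K^m$ under a composition of $m$ maps, each of norm at most $a/4$.
\end{proof}

\section{Construction Two: Shortening $\phi\times\id_N$}

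This section proves Constructions \ref{c:main} and \ref{c:four}. Construction \ref{c:pack} provides many copies of a thin neighborhood of $\supp H\times K^m$, whereas $H_N$ is supported on all of $\supp H\times N$. We will show that, for suitable $H$, the rest of $H_N$ contributes very little. Away from the equators it is nearly a sum of differences $F\circ\tau^{-1}-F$, and these generate bounded flows.

\subsection{Removing the Hamiltonian away from the equators}

By an \emph{action-angle chart} we mean an open subset of $M$ identified with $(P\times T^n,\sum du_i\wedge d\theta_i)$. Here $T^n=\RR^n/\ZZ^n$, and $P\subset\RR^n$ is open and possibly disconnected. We regard elements of $C_c^\infty(P)$ as functions on $M$, and write $e_1$ for the first basis vector of $\RR^n$.

The map in the next lemma is the composition of the reflections in two symmetric probes \cite{ABM14,Bre25}. It can also be viewed as the suspension of a contractible loop of rotations, in the spirit of \cite[Section 6.3]{Pol01}.

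\begin{lemma}\label{l:shear}
There is a symplectomorphism $\tau_0$ of $\RR^n\times T^n\times S^2_a$ covering the map $(u,y)\mapsto(u-2ye_1,y)$, with the following property. If $P\times T^n\subset M$ is an action-angle chart and $Q$ is a compact set whose closed $2a$-neighborhood lies in $P$, then some $\tau\in\Ham(M\times S^2_a)$ with $\|\tau\|\le a$ agrees with $\tau_0$ on $Q\times T^n\times S^2_a$.
\end{lemma}
\begin{proof}
The map $\sigma(u,\theta,w)=(u-y(w)e_1,\theta,R_{\theta_1}w)$ is symplectic, because
\[
(du_1-dy)\wedge d\theta_1+dy\wedge(d\vartheta+d\theta_1)=du_1\wedge d\theta_1+dy\wedge d\vartheta .
\]
Let $\xi\colon S^2_a\to[-a/2,a/2]$ be the height function along a horizontal axis. Its time-$\frac12$ map $\iota$ is a half turn, and $y\circ\iota=-y$. The flow of $\xi\circ\sigma$ is $\sigma^{-1}\phi_\xi^t\sigma$. It preserves $u-ye_1$, so it moves $u$ by at most $a$. Its time-$\frac12$ map covers $(u,y)\mapsto(u-2ye_1,-y)$. We can therefore take $\tau_0=\iota\sigma^{-1}\iota\sigma$.

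Choose $\kappa\in C_c^\infty(P)$ with values in $[0,1]$ that equals $1$ on the $2a$-neighborhood of $Q$. Let $\tau$ be the time-$\frac12$ map of $\kappa\cdot(\xi\circ\sigma)$, followed by $\id_M\times\iota$. Each of these two maps has norm at most $a/2$, and trajectories starting over $Q$ do not meet the cutoff.
\end{proof}

\begin{lemma}\label{l:cut}
Let $P\times T^n\subset M$ be an action-angle chart and $f\in C_c^\infty(P)$. Put $H=\partial f/\partial u_1$ and $C=\max|\partial^3f/\partial u_1^3|$. Suppose that the closed $3a$-neighborhood of $\supp f$ lies in $P$. Then for every $m\ge1$ and every neighborhood $V$ of $K^m\subset(S^2_a)^m$, there is a smooth function $\chi(y_1,\dots,y_m)$ with values in $[0,1]$ and support in $V$ such that
\[
\|\phi^t_{(1-\chi)H}\|\le 2ma+tCa^2\qquad\text{for all }t\ge0 .
\]
\end{lemma}
\begin{proof}
Let $\chi_0\colon\RR\to[0,1]$ be equal to $1$ near $0$, with support so small that $\chi=\prod_i\chi_0(y_i)$ is supported in $V$. Then
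\[
1-\chi=\sum_{i=1}^m\rho_i,\qquad\rho_i=(1-\chi_0(y_i))\prod_{j<i}\chi_0(y_j)\ge0 .
\]
Since $\rho_i$ vanishes near $\{y_i=0\}$, the function
\[
F_i=\rho_i\,\frac{f(u-y_ie_1)}{2y_i}
\]
is smooth. It is supported over the closed $a$-neighborhood $Q$ of $\supp f$. Apply Lemma \ref{l:shear} to $Q$ and the $i$-th sphere, and extend the resulting map by the identity of the other spheres to obtain $\tau_i$. As $\tau_i$ agrees with the model shear on $\supp F_i$,
\[
F_i\circ\tau_i^{-1}-F_i=\rho_i\,\frac{f(u+y_ie_1)-f(u-y_ie_1)}{2y_i}.
\]
By Taylor's theorem, the difference quotient is within $Cy_i^2/6\le Ca^2/24$ of $H$. Since $\sum_i\rho_i\le1$, we get
\[
(1-\chi)H=\sum_{i=1}^m\big(F_i\circ\tau_i^{-1}-F_i\big)+e,\qquad\osc e\le Ca^2 .
\]
All the functions in this formula depend only on $(u,y_1,\dots,y_m)$, so they Poisson commute. By Lemma \ref{l:sikorav}(a), the flow of each of the $m$ differences has norm at most $2a$ at all times. The time-$t$ map of $e$ has norm at most $tCa^2$.
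\end{proof}

Both Lemma \ref{l:cut} and Construction \ref{c:pack} have a cost proportional to $ma$, which stays bounded as $a\to0$. Combining them gives our main estimate.

\begin{prop}\label{p:estimate}
Let $f$, $H$ and $C$ be as in Lemma \ref{l:cut}. Suppose that $\supp H$ is displaced by the time-one map of a Hamiltonian $G$ with $|G|\le E$. Let $k\ge2$. For every sufficiently small $a>0$ there is $m$ such that $N=(S^2_a)^m$ satisfies
\[
\|\phi_H^t\times\id_N\|\le t\Big(\frac{\osc H}{k}+Ca^2\Big)+13k^3E\qquad\text{for all }t\ge0 .
\]
\end{prop}
\begin{proof}
Let $a\le E$ be small enough for Lemma \ref{l:cut}. Take $m$ and $g_1,\dots,g_k$ from Construction \ref{c:pack} with $X=\supp H$. Then $ma\le\frac{17}2k^2E$. By compactness, $K^m$ has a neighborhood $V$ such that the sets $g_j(X\times V)$ are pairwise disjoint. Take $\chi$ from Lemma \ref{l:cut}.

The functions $\chi H$ and $(1-\chi)H$ Poisson commute and add up to $H_N$. Also $\osc(\chi H)\le\osc H$, since $H$ takes the value $0$. Applying Lemma \ref{l:sikorav}(b) to the first function and Lemma \ref{l:cut} to the second gives
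\[
\|\phi_H^t\times\id_N\|\le\frac{t\osc H}{k}+\frac{kma}{2}+2ma+tCa^2 .
\]
Finally, $(\frac k2+2)ma\le\frac{3k}2\cdot\frac{17}2k^2E\le13k^3E$.
\end{proof}

\subsection{Application: closed surfaces}

We apply the estimate to a Hamiltonian whose support has very small displacement energy, but which is detected by a fixed proportion of the components of a link.

\begin{proof}[Proof of Construction \ref{c:main}]
After rescaling, $\Sigma$ has area one. Let $\gamma$ be its genus. In an open disk $W$ of area $4$, fix a closed disk of area $1$ and a compactly supported Hamiltonian whose time-one map displaces it. Let $E_0$ bound the absolute value of this Hamiltonian.

Let $q>\gamma$ be an integer and put $\beta=1/(8q)$. Embed $q$ disjoint copies of $W$ in $\Sigma$, with the area form scaled by $\beta$. This gives disjoint disks $D_1,\dots,D_q$ of area $\beta$ whose union is displaced by a Hamiltonian of absolute value at most $\beta E_0$.

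In the complement of the $D_i$, choose $\gamma$ annuli whose complement in $\Sigma$ is connected and planar, together with $7q-\gamma-1$ further disks. Choose all of these pairwise disjoint and of area $\beta$. The remaining region also has area $\beta$. Hence the boundaries of all the disks and annuli form an equal-area link with $8q+\gamma-1\le9q$ components.

Take annular neighborhoods of $\partial D_1,\dots,\partial D_q$, so thin that they miss the other components of the link and that their union is still displaced. Together they form an action-angle chart $P\times T^1$, where $P$ is a union of $q$ disjoint intervals and each $\partial D_i$ is a level of $u$. Choose $f\in C_c^\infty(P)$ such that $H=f'$ satisfies $|H|\le1$ and equals $1$ on every $\partial D_i$. Then $\int_\Sigma H\omega=0$. Lemma \ref{l:link} and Proposition \ref{p:estimate} give
\[
\|\phi_H^t\|\ge\frac t9-1,\qquad\|\phi^t_H\times\id_N\|\le\frac{2t}{k}+13k^3\beta E_0+tCa^2 .
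\]
We now choose the parameters in order. First take $t$ with $t/9-1>1/\eps$. Next take $k$ with $2t/k<\eps/3$. Then take $q$ with $13k^3\beta E_0<\eps/3$, and fix $H$, which determines $C$. Finally take $a$ small enough for Proposition \ref{p:estimate}, with $tCa^2<\eps/3$. The map $\phi=\phi^t_H$ has the required properties.
\end{proof}

\subsection{Application: a single sphere}

\begin{proof}[Proof of Construction \ref{c:four}]
Let $(z,\theta)$ be cylindrical coordinates on $S^2$. The circles $L_\pm=\{z=\pm\frac16\}$ form an equal-area link.

We first recall from \cite{HM} that $L_+\times K$ has three disjoint Hamiltonian images. In our notation the argument is as follows. Put $b=a/16$. Choose a closed proper arc $J\subset\RR/\ZZ$ so long that $(-\frac16,\frac16+b)\times J$ contains a smooth closed disk of area $\frac13$, and let $A$ be the boundary of this disk. Then $A$, $L_+$ and $L_-$ are Hamiltonian isotopic, and $L_-$ is disjoint from the other two. Choose $w(\theta)$ with $|w|\le b$ and $w'=b$ on $J$, and cut it off near the poles. Its time-one map is short and lowers $A$ by $b$, off $L_+$. So $\sep(A,L_+)\le1$, and Lemma \ref{l:step} gives the three images.

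It follows that, for some $\eta>0$, the set $\{|z-\frac16|\le\eta,\ |y|\le2\eta\}$ has three disjoint Hamiltonian images in $S^2\times S^2_a$. Let $0<\delta<\min(\eta,a/4)$. Let $H$ be a function of $z$ with values in $[0,1]$, equal to $1$ on $L_+$ and supported in $|z-\frac16|\le\delta$. By Lemma \ref{l:link},
\[
\mu(H)\ge\tfrac12-2\delta\ge0.49 .
\]
Let $\chi(y)$ take values in $[0,1]$, equal $1$ for $|y|\le\eta$, and vanish for $|y|\ge2\eta$. By Lemma \ref{l:sikorav}(b), $\mu(\chi H)\le\frac13$.

The function $(1-\chi)H$ is supported in $Y=\{|z-\frac16|\le\delta,\ |y|\ge\eta\}$. Apply Lemma \ref{l:shear} with $P=(-\frac12,\frac12)$ and $Q=[\frac16-12a,\frac16+12a]$. This is allowed because $\frac16+14a<\frac12$. For $0\le j\le11$ we obtain
\[
\tau^j(Y)=\{|z+2jy-\tfrac16|\le\delta,\ |y|\ge\eta\}.
\]
These twelve sets are pairwise disjoint since $\eta>\delta$, so $\mu((1-\chi)H)\le\frac1{12}$. The two pieces of $H_{S^2_a}$ Poisson commute. Therefore $\mu(H_{S^2_a})\le\frac13+\frac1{12}<\frac78\cdot0.49\le\frac78\mu(H)$.
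\end{proof}

\section{Construction Three: Flows with vanishing stable growth}

This section proves Construction \ref{c:growth}. For $H\in C^\infty(M)$ define
\[
\must(H)=\inf\{\mu(H_N)\;:\;N\text{ is a product of spheres of arbitrary areas}\}.
\]
This quantity is at most $\mu(H)$. It is invariant under symplectomorphisms and under adding constants, and it satisfies $\must(cH)=|c|\must(H)$ and $|\must(F)-\must(G)|\le\osc(F-G)$. If $F$ and $G$ Poisson commute, then
\[
\must(F+G)\le\must(F)+\must(G).
\]
To see this, multiply a manifold that is nearly optimal for $F$ by one that is nearly optimal for $G$, and use \eqref{eq:stab}. Letting $k\to\infty$ and $a\to0$ in Proposition \ref{p:estimate} shows that
\begin{equation}\label{eq:vanish}
\must(\partial f/\partial u_j)=0
\end{equation}
whenever $f$ is a compactly supported function of the actions in an action-angle chart and its support in $M$ is displaceable.

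\subsection{Toric flows}

Let $M^{2n}$ be a closed toric manifold with moment map $u\colon M\to\Delta$. The preimage of $\Int\Delta$ is an action-angle chart. We identify $h\in C^\infty(\Delta)$ with $h\circ u$. These functions commute, so $\must$ is a seminorm on $C^\infty(\Delta)$.

\begin{prop}\label{p:toric}
Suppose that $n\ge2$, and that every fiber over $\Int\Delta$ is displaceable, except possibly the fiber over one interior point $u_0$. If $h(u_0)=0$ and $\int_\Delta h\,du=0$, then $\must(h)=0$.
\end{prop}
\begin{proof}
Put $P=\Int\Delta\setminus\{u_0\}$. Suppose first that $h\in C_c^\infty(P)$. Cover $P$ by open cubes whose closures lie in $P$ and have displaceable preimages. Since $P$ is connected and $h$ has integral zero, $h$ is a finite sum of functions of integral zero, each compactly supported in one cube. By the compactly supported Poincar\'e lemma, each of these is a sum $\sum_j\partial f_j/\partial u_j$ with the $f_j$ compactly supported in the same cube. So $\must(h)=0$ by \eqref{eq:vanish}.

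Next we treat the boundary. Let $\Phi$ be a facet of $\Delta$. We claim that for every $\eps>0$, any $h'\in C^\infty(\Delta)$ with $|h'|\le1$ that is supported close enough to $\Phi$ has $\must(h')\le\eps$. For a vertex $v$, let $\Delta_v$ be the complement in $\Delta$ of the facets not containing $v$. Then $u^{-1}(\Delta_v)$ is symplectomorphic to an open subset of $\CC^n$, and the facets through $v$ correspond to the coordinate hyperplanes. Fix a partition of unity $\{\rho_v\}$ subordinate to the cover $\{\Delta_v\}$, and fix $k\ge2$.

If $v\notin\Phi$, then $\rho_vh'=0$ once $h'$ is supported close enough to $\Phi$. If $v\in\Phi$, then $u^{-1}(\Phi\cap\supp\rho_v)$ is a compact subset of a coordinate hyperplane. Small translations normal to the hyperplane, cut off inside the chart, give $k$ disjoint Hamiltonian images of this set, and hence of a neighborhood of it. By Lemma \ref{l:sikorav}(b), $\must(\rho_vh')\le2/k$ once $h'$ is supported close enough to $\Phi$. Summing over $v$ and taking $k$ large proves the claim.

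Now let $h$ be as in the statement, scaled so that $|h|\le1$, and let $\eps>0$. Cut $h$ off near the facets, one at a time, and then near $u_0$. The last step is a uniformly small change because $h(u_0)=0$. If the cutoffs are close enough to $\partial\Delta\cup\{u_0\}$, the resulting function $h_1\in C_c^\infty(P)$ satisfies
\[
\must(h-h_1)\le\eps,\qquad\Big|\int_\Delta h_1\,du\Big|\le\eps .
\]
Fix $h_0\in C^\infty_c(P)$ of integral one, independently of $\eps$. The first paragraph applies to $h_1-(\int h_1)h_0$, so $\must(h)\le\eps+\eps\osc h_0$. Letting $\eps\to0$ finishes the proof.
\end{proof}

\subsection{Application: the sphere and projective spaces}

It remains to remove the condition that $h(u_0)$ equal the mean of $h$. For this we add a factor carrying a circle action whose moment map has different values at the exceptional fiber and on average. The same discrepancy is what prevents certain Calabi quasimorphisms from descending to $\Ham$; see \cite{Ost06,EP09}.

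\begin{proof}[Proof of Construction \ref{c:growth}]
Let $N_0$ be the toric surface with moment polygon
\[
\Delta_0=\{(p_1,p_2)\;:\;|p_2|\le1,\ |p_1|\le2-p_2\}.
\]
This is the second Hirzebruch surface, and it is symplectomorphic to $S^2_2\times S^2_4$ \cite{AM00}. Recall that an interior fiber is displaceable if it lies less than halfway along a probe, that is, a maximal segment entering the polygon through the interior of a facet in an integrally transverse direction \cite[Lemma 2.4]{McD11}. Horizontal probes displace the interior fibers with $p_1\ne0$. Vertical probes displace those with $p_1=0$ and $p_2\ne0$. Only the fiber over the origin remains. On the other hand, $\int_{\Delta_0}p_2=-4/3\neq0$.

Let $H=h(u)$ be a function of the moment map on $\CC P^n$, $n\ge1$, and let $u_0$ be the barycenter of the simplex. Every other fiber is displaced by a permutation of the homogeneous coordinates. So $\CC P^n\times N_0$ satisfies the hypothesis of Proposition \ref{p:toric}, with exceptional point $(u_0,0)$. For a suitable constant $c$, the function
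\[
h(u)-h(u_0)+c\,p_2
\]
has integral zero. It also vanishes at $(u_0,0)$, so its stable growth rate is zero. The flow of $p_2$ is periodic, so $\must(p_2)=0$ as well. Hence $\must(H_{N_0})=0$. Since $N_0$ is a product of spheres, $\must(H)=0$.

This proves the second statement, and the first for functions of the height on $S^2$. Now let $H\in C^\infty(S^2)$ be arbitrary. As $\must$ is uniformly continuous, we may assume that $H=w\circ H_0$, where $H_0$ is Morse and $w$ is constant near each critical value of $H_0$. Then $dH$ is supported in the interiors of finitely many disjoint closed annuli $A_i$, each foliated by regular level circles of $H_0$. Each $A_i$ separates the sphere, so there is a smooth function $H_i$ with $dH_i=dH$ on $A_i$ and $dH_i=0$ elsewhere. The $H_i$ Poisson commute, and their sum differs from $H$ by a constant.

Action-angle coordinates identify $A_i$ with an annulus between two parallels, which we position so that the complementary disks have the correct areas. By Moser's argument this identification extends to a symplectomorphism of $S^2$, and it carries $H_i$ to a function of the height. Therefore $\must(H)\le\sum_i\must(H_i)=0$.
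\end{proof}

Each sphere in our constructions absorbs only a bounded amount of energy, so an unbounded loss of Hofer norm requires an unbounded number of factors. We do not know whether this is necessary.

\begin{question}\label{q:fixed}
Is there a single closed symplectic manifold $N$ for which the stabilization map $\Ham(S^2)\to\Ham(S^2\times N)$ is not a quasi-isometric embedding?
\end{question}

\end{document}
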